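\documentclass{amsart}
\usepackage{amssymb,enumerate}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}
\newcommand{\uind}{\ind^{\mathrm u}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\isub}{\trianglelefteq}
\newcommand{\M}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\bb}{\mathfrak b}
\newcommand{\NSOP}{\mathrm{NSOP}}
\newcommand{\SOP}{\mathrm{SOP}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Ch}{Ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{restateA}{Theorem \ref{cube}}
\newtheorem*{restateB}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
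\newtheorem{remark}[theorem]{Remark}

\title{Independent Cubes and Universal Models of $\NSOP_3$ Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use witnessing to strengthen the independence theorem in $\NSOP_1$ theories: three models which have been amalgamated independently in pairs can be amalgamated into a cube all of whose faces are Kim-independent.

We then apply this to Shelah's universality problem. Assume GCH, let $\lambda$ be regular and uncountable, and let $T$ be $\NSOP_3$ with $|T|<\lambda$. We find a ${<}\lambda$-closed, $\lambda^+$-cc forcing after which $2^\lambda>\lambda^+$ and $T$ has a universal model of size $\lambda^+$. After a preparatory forcing, $2^\lambda$ can be made arbitrarily large. The statement is false for $\NSOP_4$, so this locates the exact point of the $\NSOP_n$ hierarchy at which it stops being true.
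\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has a model-theoretic aim and a set-theoretic one. The first is to prove an amalgamation theorem for Kim-independence which changes the base in three directions at once. The second is to use it to decide how far up Shelah's hierarchy of strong order properties the positive results on universal models extend.

We begin with some background on the second aim. A model of $T$ of size $\kappa$ is \textit{universal} if every model of $T$ of size $\kappa$ embeds elementarily into it. Under GCH there is one in every $\kappa>|T|$, so the case of interest is when GCH fails. The standard test case is $\kappa=\lambda^+<2^\lambda$, where $\lambda=\lambda^{<\lambda}$ is uncountable and there is a club guessing sequence on the ordinals of cofinality $\lambda$. In this situation the method of Kojman and Shelah \cite{KS} rules out universal models for theories with the strict order property. Shelah extended this to $\SOP_4$ in the paper that introduced the properties $\SOP_n$ \cite{Sh96}. He later isolated the \textit{olive property}, an obstruction of the same kind which occurs in some $\NSOP_4$ theories \cite{Sh16}.

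On the positive side, Shelah proved it consistent with this situation that every simple theory of size less than $\lambda$ has a jointly universal \textit{family} of $\lambda^{++}<2^\lambda$ models of size $\lambda^+$ \cite[\S1]{Sh96}. He obtained such families for two non-simple examples as well, parametrised equivalence relations and triangle-free graphs \cite{Sh93}, and D\v{z}amonja and Shelah axiomatised the method \cite{DS04}. Theories for which a universal family of size less than $2^\lambda$ can be produced by ${<}\lambda$-closed, $\lambda^+$-cc forcing are called \textit{amenable}; see the survey \cite{Dz}. The chain condition is the point of this definition, because it preserves club guessing. A \textit{single} universal model was obtained for graphs by Shelah \cite{Sh90}, and in $\aleph_1$ for certain classes of relational structures by Mekler \cite{Me}.

These results leave one level of the hierarchy undecided: does the positive result hold for all $\NSOP_3$ theories? By theorems of Mutchnik \cite{Mu} and Chernikov \cite{Ch}, these are exactly the $\NSOP_1$ theories, so Kim-independence \cite{KR20} is available. The difficulty is that it lacks base monotonicity, while the forcing arguments have to pass independence from one level of a filtration to the next. We show that the answer is yes, and we obtain a single universal model in place of a family. To our knowledge, the latter is not in the literature even for simple theories.

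Our main tool is witnessing (Fact \ref{witnessing}), a notion treated abstractly by Miguel-G\'omez \cite{MG}. There, Kim's lemma is read as an implication between independence relations, one of which only asks that \textit{some} Morley sequence be indiscernible, and independence theorems are deduced from it without building trees. In a similar spirit, we apply witnessing repeatedly. To make an amalgam independent over a new base, we replace one of the given models by a Morley sequence over that base and amalgamate the larger configuration. Each round gains one instance of independence and keeps the earlier ones.

Let us be clear about the scope of the result. It concerns only the cardinal $\lambda^+$, for $\lambda=\lambda^{<\lambda}$ uncountable; under other cardinal arithmetic an $\NSOP_3$ theory can fail to have universal models \cite{DS06}. The definition in \cite{Dz} allows any value $\theta$ of cofinality greater than $\lambda^+$ for $2^\lambda$. We treat regular $\theta$, and for $\theta>\lambda^{++}$ we first prepare the ground model by a forcing which adds no $\lambda$-sequences. Finally, we do not characterise the amenable theories, since the generic triangle-free graph has $\SOP_3$.

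The paper is organised as follows. In \S\ref{sec:kim} we collect what we need about Kim-independence. In \S\ref{sec:cubes} we prove the amalgamation theorem:

\begin{restateA}
Let $T$ be $\NSOP_1$. For $\{i,j,k\}=\{1,2,3\}$, let $M\prec A_i\prec A_{ij}$ be models such that $A_i\ind_M A_j$ in $A_{ij}$. Then $A_{12}$, $A_{13}$ and $A_{23}$ can be amalgamated over the $A_i$ so that $A_{ij}\ind_{A_i}A_{ik}$ for each of the three values of $i$.
\end{restateA}

In \S\ref{sec:layered} we introduce small approximations to a filtered model and to a family of embeddings into it. In \S\ref{sec:forcing} we force with them and prove the chain condition. The outline of this forcing is due to Shelah \cite{Sh90} and Mekler \cite{Me}: add a generic model, embed every other model along its own almost disjoint set of levels, and amalgamate conditions level by level. What we add is a way of restricting which earlier embeddings each new model may depend on, so that a single cube suffices at each level. In \S\ref{sec:universal} we deduce the main result. Here $\bb(\lambda^+)$ is the bounding number at $\lambda^+$, and the hypothesis on $\theta$ holds whenever $\theta=2^{\lambda^+}=\lambda^{++}$.

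\begin{restateB}
Let $\lambda=\lambda^{<\lambda}$ be uncountable and suppose that $\bb(\lambda^+)=2^{\lambda^+}=\theta$. Let $T$ be $\NSOP_3$ with $|T|<\lambda$. Then some ${<}\lambda$-closed, $\lambda^+$-cc poset forces that $2^\lambda=\theta$ and that $T$ has a universal model of size $\lambda^+$.
\end{restateB}

Lastly, in \S\ref{sec:sharp} we recall Shelah's argument showing that $\NSOP_3$ cannot be replaced by $\NSOP_4$.

\subsection*{Keywords}
Model theory; universal models; Kim-independence; NSOP1; NSOP3; forcing

\section{Kim-independence and witnessing}\label{sec:kim}

All theories are complete and have infinite models. Until \S\ref{sec:universal}, $T$ is an $\NSOP_1$ theory with monster model $\M$, and $\ind$ denotes Kim-independence over models. Tuples may be infinite. Independence inside an arbitrary model of $T$ is evaluated after embedding that model in $\M$. We write $a\uind_M b$ if $\tp(a/Mb)$ is finitely satisfiable in $M$.

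\begin{fact}\label{basic}
Let $M\prec N$ be models of $T$.
\begin{enumerate}[(i)]
\item The relation $\ind$ is invariant, monotone and symmetric, has finite character, and is implied by $\uind$. If $A\ind_MB$, then $MA\ind_MMB$ and $A\cap B\subseteq M$.
\item \textup{Extension:} if $a\ind_Mb$, then for every $c$ there is $a'\equiv_{Mb}a$ with $a'\ind_Mbc$.
\item \textup{Type-definability:} among the triples $(a,M,b)$ in which $\tp(Mb)$ is fixed, the condition $a\ind_Mb$ is expressed by a partial type.
\item \textup{Independence theorem:} if $a\equiv_Ma'$, $a\ind_Mb$, $a'\ind_Mc$ and $b\ind_Mc$, then there is $a''\ind_Mbc$ with $a''\equiv_{Mb}a$ and $a''\equiv_{Mc}a'$.
\item \textup{Transitivity:} if $a\ind_MN$ and $a\ind_Nb$, then $a\ind_MNb$.
\item If $b\ind_MN$ and $c\ind_MN$, then there is $c'\equiv_Nc$ with $bc'\ind_MN$ and $b\ind_Nc'$.
\end{enumerate}
\end{fact}

Parts (i)--(iv) are from \cite{KR20}, part (v) is the main theorem of \cite{KR21}, and part (vi) is \cite[Lemma 3.2]{KR21}. We use (i) without comment.

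\begin{definition}
A sequence $(b_n)_{n<\omega}$ is \textbf{$\ind$-Morley over $M$} if it is $M$-indiscernible and $b_n\ind_Mb_{<n}$ for all $n$. We define \textbf{$\uind$-Morley} sequences in the same way.
\end{definition}

\begin{fact}[Witnessing, \cite{KR20,KR21}]\label{witnessing}
The following are equivalent:
\begin{enumerate}[(i)]
\item $a\ind_Mb$.
\item Some $\uind$-Morley sequence over $M$ starting at $b$ is $Ma$-indiscernible.
\item Some $\ind$-Morley sequence over $M$ starting at $b$ is $Ma$-indiscernible.
\end{enumerate}
\end{fact}

In the notation of \cite[\S4]{MG}, this says that $\ind=(\uind)^\times=\ind^\times$.

\begin{remark}\label{absolute}
Being $\NSOP_1$ is absolute. So is the relation $a\ind_Mb$. Indeed, by Kim's lemma \cite[Theorem 3.16]{KR20}, it holds iff $\tp(a/Mb)$ is consistent along one fixed $\uind$-Morley sequence over $M$ starting at $b$, and such a sequence stays $\uind$-Morley in any forcing extension.
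\end{remark}

Results on unions of chains appear in \cite{KR21}. We include a proof of the form that we need.

\begin{lemma}[Continuity]\label{continuity}
Let $(M_i)_{i<\rho}$ be an elementary chain, and let $(A_i)_{i<\rho}$ and $(B_i)_{i<\rho}$ be increasing, with $A_i\ind_{M_i}B_i$ for all $i$. Then $\bigcup_iA_i\ind_{M}\bigcup_iB_i$, where $M=\bigcup_iM_i$.
\end{lemma}

\begin{proof}
By finite character, we may assume that $A_i=a$ and $B_i=b$ for all $i$. For each $i$, choose an $M_ia$-indiscernible $\uind$-Morley sequence $I_i$ over $M_i$ starting at $b$. Take an ultrafilter on $\rho$ containing the final segments, and work in the ultrapower of a model containing all these objects. Let $M^*\succ M$ and $I^*$ be the ultraproducts of the $M_i$ and of the $I_i$. By {\L}o\'s's theorem, $I^*$ is an $M^*a$-indiscernible $\uind$-Morley sequence over $M^*$ starting at $b$, so $a\ind_{M^*}b$. Since each $M_i$ lies in $M$, {\L}o\'s's theorem also gives $M^*\uind_Ma$. Hence $a\ind_Mb$ by transitivity.
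\end{proof}

\section{Independent cubes}\label{sec:cubes}

In this section we prove the amalgamation theorem, obtaining its three instances of independence one at a time.

\begin{definition}
A \textbf{corner} $\mathbf A$ consists of a \textbf{base} $M\models T$, three \textbf{vertices} $A_1,A_2,A_3\succ M$, and three \textbf{faces} $A_{ij}=A_{ji}\succ A_i,A_j$, such that $A_i\ind_MA_j$ in $A_{ij}$. The faces are not assumed to lie in a common model.

An \textbf{amalgam} of $\mathbf A$ is a triple of elementary embeddings $A_{ij}\to\M$ which agree on each vertex. We identify the faces with their images. The amalgam is \textbf{independent at $A_i$} if $A_{ij}\ind_{A_i}A_{ik}$, where $\{i,j,k\}=\{1,2,3\}$.
\end{definition}

\begin{lemma}\label{plain}
Every corner has an amalgam.
\end{lemma}

\begin{proof}
Embed $A_{12}$ in $\M$. Then embed $A_{13}$ over $A_1$ and $A_{23}$ over $A_2$. This gives two copies of $A_3$. By the independence theorem, they can be made to coincide by applying automorphisms fixing $A_1$ and $A_2$ respectively.
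\end{proof}

\begin{definition}
A \textbf{fan} over $\mathbf A$ is a corner with base $M$, vertices $\tilde A_1,A_2,A_3$ and faces $\tilde A_{12},\tilde A_{13},A_{23}$, together with the following maps for each $n<\omega$: an elementary embedding $A_1\to\tilde A_1$ over $M$, with image $A_1^n$, and for $j=2,3$ an extension of it to an elementary embedding $A_{1j}\to\tilde A_{1j}$ over $A_j$, with image $A^n_{1j}$. We require that
\begin{equation}\label{fan-a}
A^n_{13}\ind_{A_3}A^{<n}_{13}\quad\text{in }\tilde A_{13},\text{ for all }n.
\end{equation}
The fan is \textbf{strong} if, in addition,
\begin{equation}\label{fan-b}
A^n_{12}\ind_{A^n_1}\tilde A_1\quad\text{in }\tilde A_{12},\text{ for all }n.
\end{equation}
\end{definition}

The next lemma is where witnessing is used.

\begin{lemma}\label{extraction}
Suppose we are given an amalgam of a fan over $\mathbf A$. Then $\mathbf A$ has an amalgam which is independent at $A_3$ and has both of the following properties:
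\begin{enumerate}[(i)]
\item It is independent at $A_2$, provided that the given amalgam is.
\item It is independent at $A_1$, provided that the fan is strong and the given amalgam is independent at $\tilde A_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the given amalgam, and let $d_n$ enumerate $(A^n_{12},A^n_{13})$ through the embeddings of the fan. Each pair $(d_n,A_{23})$ is an amalgam of $\mathbf A$. Under the proviso in (i), each of them is independent at $A_2$, by monotonicity. Under the proviso in (ii), we have \eqref{fan-b} and $A^n_{12}\ind_{\tilde A_1}\tilde A_{13}$, so each of them is independent at $A_1^n$, by transitivity.

By Ramsey's theorem and compactness, there is an $A_{23}$-indiscernible sequence of tuples $d'_n=(B^n_{12},B^n_{13})$ which satisfies every formula over $A_{23}$ that holds of all increasing tuples from $(d_n)_{n<\omega}$. Then $(d'_0,A_{23})$ is an amalgam of $\mathbf A$, and it has properties (i) and (ii) by type-definability. For the same reason \eqref{fan-a} passes to the new sequence, since $\tp(A^n_{13}/A_3)$ does not depend on $n$. So $(B^n_{13})_{n<\omega}$ is $\ind$-Morley over $A_3$ and indiscernible over $A_{23}$. By Fact \ref{witnessing}, $A_{23}\ind_{A_3}B^0_{13}$.
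\end{proof}

\begin{lemma}\label{fans}
Every corner has a fan.
\end{lemma}

\begin{proof}
Embed $A_{13}$ in $\M$. We choose $A^n_{13}\equiv_{A_3}A_{13}$ inductively, so that \eqref{fan-a} holds and $A_1^{\le n}\ind_MA_3$. By Fact \ref{basic}(vi), there is $A^n_1\equiv_{A_3}A_1$ with $A_1^{\le n}\ind_MA_3$ and $A^n_1\ind_{A_3}A_1^{<n}$. By extension, we may move $A_1^n$ over $A_3A_1^{<n}$ so that $A_1^n\ind_{A_3}A_{13}^{<n}$. By extension on the other side, we may then complete $A^n_1A_3$ to a copy $A^n_{13}$ of $A_{13}$ satisfying \eqref{fan-a}.

By finite character and extension, there is a model $\tilde A_1$ containing every $A_1^n$ with $\tilde A_1\ind_MA_3$. Let $\tilde A_{13}$ be a model containing $\tilde A_1$ and every $A^n_{13}$.

From $A_1^n\ind_MA_3$ and $A^n_1\ind_{A_3}A_1^{<n}$, transitivity gives $A^n_1\ind_MA_1^{<n}$. So, by repeated use of the independence theorem and compactness, we can embed $A_2$ in $\M$ so that $A_2\ind_MA_1^{<\omega}$ and each $A_1^nA_2$ has the type that $A_1A_2$ has in $A_{12}$. By extension, we may assume that $A_2\ind_M\tilde A_1$. Complete each $A^n_1A_2$ to a copy $A^n_{12}$ of $A_{12}$, and let $\tilde A_{12}$ be a model containing these copies and $\tilde A_1$.
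\end{proof}

\begin{corollary}\label{two}
Every corner has an amalgam which is independent at any two prescribed vertices.
\end{corollary}

\begin{proof}
By Lemmas \ref{plain}, \ref{extraction} and \ref{fans}, every corner has an amalgam which is independent at its third vertex. After relabelling, this gives independence at any one prescribed vertex. In particular, a fan over $\mathbf A$ has an amalgam which is independent at $A_2$. By Lemma \ref{extraction}(i), $\mathbf A$ has an amalgam which is independent at $A_2$ and $A_3$. Now relabel again.
\end{proof}

\begin{lemma}\label{strong}
Every corner has a strong fan.
\end{lemma}

\begin{proof}
We build elementary chains $(E^n)_{n<\omega}$ and $(E^n_j)_{n<\omega}$ for $j=2,3$, such that $E^n,A_j\prec E^n_j$ and $E^n\ind_MA_j$ in $E_j^n$. Start with $E^0=M$ and $E^0_j=A_j$.

At step $n$, let $E^{n+1}\succ E^n$ be a model containing a copy $A^n_1$ of $A_1$ over $M$ with $A_1^n\ind_ME^n$. For $j=2,3$, consider the corner with base $M$, vertices $A^n_1,E^n,A_j$, and faces $E^{n+1}$, $E^n_j$ and a copy $A^n_{1j}$ of $A_{1j}$. Using Corollary \ref{two}, amalgamate it independently at $E^n$ and $A_1^n$ if $j=2$, and independently at $E^n$ and $A_3$ if $j=3$. Let $E^{n+1}_j$ be a model containing the amalgam. Independence at $E^n$ says that
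\begin{equation}\label{chain}
E^n_j\ind_{E^n}E^{n+1}.
\end{equation}
Together with $A_j\ind_ME^n$, this gives $A_j\ind_ME^{n+1}$ by transitivity, so the construction continues.

Let $\tilde A_1=\bigcup_nE^n$ and $\tilde A_{1j}=\bigcup_nE^n_j$. By finite character, these form a corner with $A_{23}$. Independence at $A_3$ in step $n$ gives \eqref{fan-a}, since $A^{<n}_{13}\subseteq E^n_3$. Independence at $A_1^n$ gives $A^n_{12}\ind_{A^n_1}E^{n+1}$. For $m>n$ we have $A^n_{12}\subseteq E^m_2$, so by \eqref{chain} and transitivity, $A^n_{12}\ind_{A^n_1}E^m$ implies $A^n_{12}\ind_{A^n_1}E^{m+1}$. Now \eqref{fan-b} follows by finite character.
\end{proof}

\begin{theorem}\label{cube}
Every corner has an amalgam which is independent at all three vertices.
\end{theorem}

\begin{proof}
Take a strong fan. By Corollary \ref{two}, it has an amalgam which is independent at $\tilde A_1$ and $A_2$. Apply Lemma \ref{extraction}.
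\end{proof}

\begin{remark}
In a simple theory, Theorem \ref{cube} follows quickly from base monotonicity. For $\NSOP_1$ theories, its closest precedent is the ``algebraically reasonable'' independence theorem of Kruckman and Ramsey \cite{KrR}, which gives algebraic independence over the larger bases. Other results on changing the base are in \cite{KR21} and \cite[\S2.2]{Bo}. Applying the independence theorem to whole Morley sequences is a device already used in that literature.
\end{remark}

\section{Layered models and diagrams}\label{sec:layered}

From now on, $\lambda=\lambda^{<\lambda}$ is uncountable, $|T|<\lambda$, and \textbf{small} means of size less than $\lambda$. Fix a small model $M_0\models T$ which is disjoint from $\lambda^+\times\lambda$, and let $U=M_0\cup(\lambda^+\times\lambda)$.

The \textbf{level} of $(\gamma,i)$ is $\gamma$, and the levels of a set $X\subseteq U$ are those of its elements. We write $X\res\gamma=X\cap(M_0\cup(\gamma\times\lambda))$. A map $f$ between subsets of $U$ is \textbf{level-preserving} if it extends the identity on $M_0$ and preserves levels. We write $f\res\gamma$ for its restriction to $U\res\gamma$.

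\begin{definition}
A \textbf{layered model} is a model $C\succ M_0$ with universe contained in $U$ such that $C\res\gamma\prec C$ for all $\gamma$. For layered models $B$ and $C$, we write $B\isub C$ if $B\prec C$ and $B\ind_{B\res\gamma}C\res\gamma$ for all $\gamma<\lambda^+$.
\end{definition}

\begin{lemma}\label{layered}
Let $B\prec C$ be layered models.
\begin{enumerate}[(i)]
\item The relation $\isub$ is transitive, $C\res\gamma\isub C$, and $B\isub C$ implies $B\res\gamma\isub C\res\gamma$.
\item If $B\res(\gamma+1)\ind_{B\res\gamma}C\res\gamma$ for all $\gamma$, then $B\isub C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from transitivity and monotonicity of $\ind$. For (ii), fix $\gamma$ and prove $C\res\gamma\ind_{B\res\gamma}B\res\xi$ by induction on $\xi\ge\gamma$, using transitivity at successors and finite character at limits.
\end{proof}

\begin{definition}
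A \textbf{diagram} is a tuple $p=(C^p,(f^p_\alpha)_{\alpha\in u^p})$, where $C^p$ is a small layered model, $u^p$ is a small set of ordinals called \textbf{indices}, and each $f^p_\alpha$ is a level-preserving bijection from a set $D^p_\alpha\subseteq U$ onto a layered model $B^p_\alpha\isub C^p$.

We write $s\le p$ if $C^p\isub C^s$, $u^p\subseteq u^s$, and for all $\alpha\in u^p$ we have $f^p_\alpha\subseteq f^s_\alpha$ and
\begin{equation}\label{promise}
B^s_\alpha\res\gamma\ind_{B^p_\alpha\res\gamma}C^p\res\gamma\qquad\text{for all }\gamma<\lambda^+.
\end{equation}
In this case, $\Ch(s,p)=\{\alpha\in u^p:f^s_\alpha\ne f^p_\alpha\}$ is the set of \textbf{changed} indices.
\end{definition}

There are two ways to restrict a diagram. We obtain $p\res\gamma$ by restricting $C^p$ and each $f^p_\alpha$ to $U\res\gamma$, and we say that $p$ \textbf{lives below $\gamma$} if $p=p\res\gamma$. For a set $Z$, we obtain $p[Z]$ by keeping $C^p$ and forgetting the indices outside $Z$.

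\begin{lemma}\label{diagrams}
The relation $\le$ is a partial order. Both restrictions preserve it, and $p\le p\res\gamma$ and $p\le p[Z]$. The coordinatewise union of a small descending sequence of diagrams is a diagram, and it is the greatest lower bound of the sequence.
\end{lemma}

\begin{proof}
Let $s\le r\le p$ and $\alpha\in u^p$. Then $C^p\res\gamma$ is independent from $B^r_\alpha\res\gamma$ over $B^p_\alpha\res\gamma$. Being contained in $C^r\res\gamma$, it is also independent from $B^s_\alpha\res\gamma$ over $B^r_\alpha\res\gamma$. So $s\le p$ by transitivity. For $p\le p\res\gamma$, condition \eqref{promise} follows from $B^p_\alpha\isub C^p$. The other claims about restrictions are clear. The union is a diagram by Lemma \ref{continuity}, a lower bound by finite character, and the greatest one by Lemma \ref{continuity} again.
\end{proof}

The following lemma is our only use of Theorem \ref{cube}. It carries an extension of the lower part of a diagram up by one level, provided that at most one changed index is present at that level.

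\begin{lemma}\label{onelevel}
Let $q$ and $r$ be diagrams living below $\gamma+1$ and $\gamma$ respectively, with $r\le q\res\gamma$. Let $v$ be the set of $\beta\in\Ch(r,q\res\gamma)$ such that $\gamma$ is a level of $D^q_\beta$. For $\beta\notin u^q$, read $f^q_\beta$ as empty.
\begin{enumerate}[(i)]
\item If $v=\varnothing$, then there is a diagram $s\le q$ living below $\gamma+1$ such that $s\res\gamma=r$ and $f^s_\beta=f^r_\beta\cup f^q_\beta$ for all $\beta\in u^r$.
\item Suppose that $v\subseteq\{\alpha\}$, where $\alpha\in u^q$. Let $D$ be a small model of $T$ with $D^q_\alpha\subseteq D\subseteq U\res(\gamma+1)$ and $D\res\gamma=D^r_\alpha$. Suppose that $f^q_\alpha$ and $f^r_\alpha$ are elementary as partial maps on $D$, and that $D^q_\alpha\ind_{D^q_\alpha\res\gamma}D^r_\alpha$ in $D$. Then there is $s$ as in (i), except that $f^s_\alpha$ is an elementary embedding of $D$ extending $f^r_\alpha\cup f^q_\alpha$.
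\end{enumerate}
\end{lemma}

\begin{proof}
In case (ii), consider the corner with base $B^q_\alpha\res\gamma$, vertices $C^q\res\gamma$, $B^r_\alpha$, $B^q_\alpha$, and faces $C^r$, $C^q$, $D$. Here $B^r_\alpha$ and $B^q_\alpha$ sit inside $D$ through the inverses of $f^r_\alpha$ and $f^q_\alpha$. The vertices are independent in $C^r$ by \eqref{promise}, in $C^q$ because $B^q_\alpha\isub C^q$, and in $D$ by assumption. Theorem \ref{cube} gives an amalgam in which, writing $B$ for the image of $D$,
\[
\text{(a) } C^q\ind_{C^q\res\gamma}C^r,\qquad
\text{(b) } B\ind_{B^r_\alpha}C^r,\qquad
\text{(c) } B\ind_{B^q_\alpha}C^q.
\]
In case (i), use extension to amalgamate $C^q$ and $C^r$ so that (a) holds, and ignore what is said below about $\alpha$.

Let $C^s$ be a small model containing the amalgam. By (a), the images of $C^q$ and $C^r$ meet exactly in $C^q\res\gamma$. So we may assume that both are included in $C^s$ by the identity, and that all other elements of $C^s$ have level $\gamma$. Then $C^s$ is layered and $C^s\res\gamma=C^r$. By (a) and Lemma \ref{layered}(ii), $C^q\isub C^s$.

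It remains to check, for each index $\beta$, that $B^s_\beta\isub C^s$ and, if $\beta\in u^q$, that $B^s_\beta\ind_{B^q_\beta}C^q$. The other instances of \eqref{promise} are given by $r\le q\res\gamma$.

Suppose that $\beta=\alpha$. By (b), $B\cap C^r=B^r_\alpha$, so the embedding $f^s_\alpha\colon D\to B$ is level-preserving. By (b) and Lemma \ref{layered}(ii), $B\isub C^s$. The independence is (c).

Suppose that $\beta\neq\alpha$ and $\gamma$ is a level of $D^q_\beta$. Then $\beta$ is unchanged, so $B^s_\beta=B^q_\beta\isub C^q\isub C^s$, and the independence is trivial.

In the remaining case, $B^s_\beta=B^r_\beta\isub C^r\isub C^s$. If $\beta\in u^q$, then $B^r_\beta\ind_{B^q_\beta}C^q\res\gamma$ by \eqref{promise}, and so $B^r_\beta\ind_{B^q_\beta}C^q$ by (a) and transitivity.
\end{proof}

\section{The forcing}\label{sec:forcing}

We will force with diagrams. The models $C^p$ approximate the universal model, and the maps $f^p_\alpha$ approximate an embedding of a model $H_\alpha$, which may depend on the universal model and on the earlier embeddings. To learn about $H_\alpha$ we must therefore extend earlier embeddings. Schedules keep track of which ones, so that Lemma \ref{onelevel} remains applicable.

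\subsection{Systems}
Suppose that we are given sets $A_\beta\subseteq\lambda^+$, and sequences $Z_\beta=(Z_\beta(\gamma))_{\gamma<\lambda^+}$ of sets of indices.

\begin{definition}
A \textbf{schedule} is a $\subseteq$-increasing sequence $Z=(Z(\gamma))_{\gamma<\lambda^+}$ of sets of indices such that $\beta\in Z(\gamma)$ implies $Z_\beta(\gamma)\subseteq Z(\gamma)$. A level $\gamma$ is \textbf{busy} for $Z$ if $\gamma\in A_\beta$ for some $\beta\in Z(\gamma)$. It is a \textbf{clash} of $Z$ if this holds for two different $\beta\in Z(\gamma)$. Unions of schedules are taken levelwise.
\end{definition}

A \textbf{witness function} for a layered model $H$ assigns to each formula $\phi(x,y)$, each $\xi<\lambda^+$ and each finite tuple $a$ from $H$ a tuple $F(\phi,\xi,a)$ from $H\res\xi$, which satisfies $\phi(x,a)$ if any tuple from $H\res\xi$ does. The \textbf{$\gamma$-questions} about $(H,F)$ ask for the truth values of formulas at $a$, and for the values $F(\phi,\gamma,a)$ and $F(\phi,\gamma+1,a)$, where $a$ ranges over the finite tuples from $H\res(\gamma+1)$.

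\begin{definition}\label{system}
We define \textbf{systems} $(A_\alpha,Z_\alpha,\dot H_\alpha,\dot F_\alpha)_{\alpha<\alpha^*}$ and their posets $(\PP_\alpha)_{\alpha\le\alpha^*}$ by simultaneous recursion. For a diagram $p$, write
\[
p^{\beta,\gamma}=(p\res\gamma)[Z_\beta(\gamma)\setminus\{\beta\}].
\]
The poset $\PP_\alpha$, ordered by $\le$, consists of the diagrams $p$ with $u^p\subseteq\alpha$ such that, for each $\beta\in u^p$ and each level $\gamma$ of $D^p_\beta$:
\begin{enumerate}
\item[$(*)_{\beta,\gamma}$] $p^{\beta,\gamma}$ belongs to $\PP_\beta$ and forces that $f^p_\beta\res(\gamma+1)$ is a partial elementary map from $\dot H_\beta$ to $C^p$, and that $D^p_\beta\res(\gamma+1)\ind_{D^p_\beta\res\gamma}\dot H_\beta\res\gamma$.
\end{enumerate}
For each $\alpha<\alpha^*$ we require:
\begin{enumerate}[(S1)]
\item $\dot H_\alpha$ and $\dot F_\alpha$ are $\PP_\alpha$-names for a layered model with universe $M_0\cup(A_\alpha\times\lambda)$ and a witness function for it.
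\item $Z_\alpha$ is a schedule with $\alpha\in Z_\alpha(\gamma)\subseteq\alpha+1$ for all $\gamma$. It has no clashes, and its set of busy levels is nonstationary.
\item For each $\beta<\alpha$, the clashes of $Z_\alpha\cup Z_\beta$ are bounded in $\lambda^+$.
\item For $\gamma\in A_\alpha$, each $\gamma$-question about $(\dot H_\alpha,\dot F_\alpha)$ is decided by the members of some maximal antichain of $\PP_\alpha$, all of which live below $\gamma$ and have their indices in $Z_\alpha(\gamma)$.
\end{enumerate}
\end{definition}

The independence in $(*)_{\beta,\gamma}$ is over a model, since $f^p_\beta$ maps $D^p_\beta\res\gamma$ elementarily onto one. Note also that the levels of $D^p_\beta$ must lie in $A_\beta$.

For the rest of this section, fix a system and let $\PP=\PP_{\alpha^*}$. For $\xi\le\lambda^+$, call a set $Z\subseteq\alpha^*$ \textbf{$\xi$-closed} if $Z_\beta(\gamma)\subseteq Z$ whenever $\beta\in Z$ and $\gamma<\xi$. Every ordinal $\alpha\le\alpha^*$ is $\lambda^+$-closed, and $Z_\beta(\gamma)\setminus\{\beta\}$ is $\gamma$-closed.

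\begin{lemma}\label{poset}
\begin{enumerate}[(i)]
\item If $p\in\PP$ and $Z$ is $\xi$-closed, then $(p\res\xi)[Z]\in\PP$.
\item Let $s$ be a diagram with $u^s\subseteq\alpha^*$. Suppose that, for each $\beta\in u^s$ and each level $\gamma$ of $D^s_\beta$, either $s$ satisfies $(*)_{\beta,\gamma}$, or there is $p\in\PP$ with $s\le p$ and $f^p_\beta\res(\gamma+1)=f^s_\beta\res(\gamma+1)$. Then $s\in\PP$.
\item $\PP$ is closed under unions of small descending sequences.
\item If $r,t\in\PP$, $u^t\subseteq Z$ and $t\le r[Z]$, then there is $s\le r,t$ in $\PP$ with $C^s=C^t$ and $\Ch(s,r)\subseteq Z$. Each $\PP_\alpha$ is a complete subposet of $\PP$.
\item Let $\gamma\in A_\alpha$, and let $r\in\PP$ live below $\gamma$. For each $\gamma$-question about $(\dot H_\alpha,\dot F_\alpha)$, there is $s\le r$ in $\PP$, living below $\gamma$, such that $s^{\alpha,\gamma}$ decides it and $\Ch(s,r)\subseteq Z_\alpha(\gamma)$.
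\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\beta\in Z$ and $\gamma<\xi$, the restriction alters neither $p^{\beta,\gamma}$ nor $f^p_\beta\res(\gamma+1)$.

(ii) We check $(*)_{\beta,\gamma}$ by induction on $\beta$. By the induction hypothesis $s[\beta]\in\PP_\beta$, so $s^{\beta,\gamma}\in\PP_\beta$ by (i). If $p$ is as in the statement, then $s^{\beta,\gamma}\le p^{\beta,\gamma}$, and so $s^{\beta,\gamma}$ forces what is required.

(iii) Let $s$ be the union of $(p_i)_{i<\rho}$. Inductively as in (ii), $s^{\beta,\gamma}$ is a condition below every $p_i^{\beta,\gamma}$. So it forces the statement of $(*)_{\beta,\gamma}$ about $p_i$ for all large $i$. Now apply Lemma \ref{continuity} in the extension.

(iv) Let $s$ be $t$ together with the maps $f^r_\beta$ for $\beta\in u^r\setminus Z$. For these $\beta$ we have $B^r_\beta\isub C^r\isub C^t$, so $s$ is a diagram. Clearly $s\le r,t$, and so $s\in\PP$ by (ii). Taking $Z=\alpha$, we see that every extension of $r[\alpha]$ in $\PP_\alpha$ is compatible with $r$. Since $r\mapsto r[\alpha]$ preserves the order and fixes $\PP_\alpha$, the subposet $\PP_\alpha$ is complete.

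(v) Let $Z=Z_\alpha(\gamma)\setminus\{\alpha\}$, so that $r[Z]\in\PP_\alpha$ by (i). Choose $t\in\PP_\alpha$ below both $r[Z]$ and a member $a$ of the antichain given by (S4). Both of these live below $\gamma$ and have their indices in $Z$, so we may replace $t$ by $(t\res\gamma)[Z]$. Now apply (iv).
\end{proof}

\subsection{Lifting and the chain condition}
For $\xi<\lambda^+$, consider the following density statement:
\begin{enumerate}
\item[$(\dagger)_\xi$] If $q\in\PP$ lives below $\xi$, $\alpha\in u^q$ and $x\in(A_\alpha\cap\xi)\times\lambda$, then there is $s\le q$ in $\PP$, living below $\xi$, with $x\in D^s_\alpha$ and $\Ch(s,q)\subseteq Z_\alpha(\xi)$.
\end{enumerate}

\begin{lemma}\label{step}
Assume $(\dagger)_\gamma$. Let $q,r\in\PP$ live below $\gamma+1$ and $\gamma$ respectively, with $r\le q\res\gamma$. Let $\alpha\in u^q$ with $\gamma\in A_\alpha$, and suppose that $\gamma\notin A_\beta$ for all $\beta\in\Ch(r,q\res\gamma)\setminus\{\alpha\}$. Then, for any $x\in\{\gamma\}\times\lambda$, there is $s\le q,r$ in $\PP$, living below $\gamma+1$, such that $x\in D^s_\alpha$ and
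\[
\Ch(s,q)\subseteq\Ch(r,q\res\gamma)\cup Z_\alpha(\gamma).
\]
\end{lemma}

\begin{proof}
We build conditions $r=r_0\ge r_1\ge\cdots$ living below $\gamma$, with $\Ch(r_{n+1},r_n)\subseteq Z_\alpha(\gamma)$, and small sets $X_0\subseteq X_1\subseteq\cdots$. Start with $X_0=D^q_\alpha\cup D^r_\alpha\cup\{x\}$. Given $r_n$ and $X_n$, apply $(\dagger)_\gamma$ and Lemma \ref{poset}(v) a small number of times, taking unions at limits. This yields $r_{n+1}$ such that $X_n\res\gamma\subseteq D^{r_{n+1}}_\alpha$ and $r_{n+1}^{\alpha,\gamma}$ decides all $\gamma$-questions about $(\dot H_\alpha,\dot F_\alpha)$ with parameters in $X_n$. Let $X_{n+1}$ consist of $X_n$, $D^{r_{n+1}}_\alpha$, and the entries of the values of $\dot F_\alpha$ just decided.

Let $r_*$ be the union of the $r_n$, let $t=r_*^{\alpha,\gamma}$, and let $D=\bigcup_nX_n$. Then $D\res\gamma=D^{r_*}_\alpha$. The condition $t$ decides every formula with parameters in $D$, so $D$ carries a structure in the ground model. It also forces that $D$ is closed under $\dot F_\alpha(\cdot,\gamma,\cdot)$ and $\dot F_\alpha(\cdot,\gamma+1,\cdot)$. By the Tarski--Vaught test and the definition of $\uind$,
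\begin{equation}\label{forced}
t\Vdash\quad D\res\gamma\prec D\prec\dot H_\alpha\quad\text{and}\quad\dot H_\alpha\res\gamma\uind_{D\res\gamma}D.
\end{equation}

We check the hypotheses of Lemma \ref{onelevel}(ii) for $q$, $r_*$ and $D$. For every $\gamma'\le\gamma$, the condition $t$ extends $q^{\alpha,\gamma'}$ and $r_*^{\alpha,\gamma'}$. So it forces that $f^q_\alpha$ and $f^{r_*}_\alpha$ are elementary as partial maps on $D$, and that $D^q_\alpha\ind_{D^q_\alpha\res\gamma}D\res\gamma$. By Remark \ref{absolute}, these statements are true. Next,
\[
\Ch(r_*,q\res\gamma)\subseteq\Ch(r,q\res\gamma)\cup Z_\alpha(\gamma).
\]
No index $\beta\ne\alpha$ on the right has $\gamma\in A_\beta$, by our assumption and because $\gamma$ is not a clash of $Z_\alpha$.

Let $s$ be the diagram given by Lemma \ref{onelevel}(ii). Then $s\le q$ and $s\le s\res\gamma=r_*$. Since $s^{\alpha,\gamma}=t$, condition $(*)_{\alpha,\gamma}$ holds by \eqref{forced}. For every other pair of an index and a level, one of $r_*$ and $q$ serves as $p$ in Lemma \ref{poset}(ii). So $s\in\PP$, and it has the required properties.
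\end{proof}

\begin{proposition}\label{lifting}
Let $\xi<\lambda^+$.
\begin{enumerate}[(i)]
\item Let $\delta\le\xi$, and let $Z$ be a schedule with no clashes in $[\delta,\xi)$. Let $q,r\in\PP$ live below $\xi$ and $\delta$ respectively, with $r\le q\res\delta$ and $\Ch(r,q\res\delta)\subseteq Z(\delta)$. Then there is $s\le q,r$ in $\PP$, living below $\xi$, with $\Ch(s,q)\subseteq Z(\xi)$.
\item $(\dagger)_\xi$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove both parts by induction on $\xi$. So we may use Lemma \ref{step} at every $\gamma<\xi$.

(i) We build a descending sequence $(s_\gamma)_{\delta\le\gamma\le\xi}$ in $\PP$, starting with $s_\delta=r$, such that $s_\gamma$ lives below $\gamma$, $s_\gamma\le q\res\gamma$, and $\Ch(s_\gamma,q\res\gamma)\subseteq Z(\gamma)$. Then $s=s_\xi$ is as required.

If $\gamma$ is not a level of $C^q$, let $s_{\gamma+1}=s_\gamma$. Suppose that it is. If some $\alpha\in\Ch(s_\gamma,q\res\gamma)$ has $\gamma\in A_\alpha$, then $\alpha$ is unique, since $\gamma$ is not a clash of $Z$. We obtain $s_{\gamma+1}$ by applying Lemma \ref{step} to $q\res(\gamma+1)$ and $s_\gamma$, with any $x$. The changed indices stay in $Z(\gamma)$, because $\alpha\in Z(\gamma)$ implies $Z_\alpha(\gamma)\subseteq Z(\gamma)$. If there is no such $\alpha$, we obtain $s_{\gamma+1}$ from Lemma \ref{onelevel}(i). It belongs to $\PP$ by Lemma \ref{poset}(ii).

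At a limit $\gamma$, take the union. Since $C^q$ has a small set of levels, the sequence takes only a small number of values, so $s_\gamma\in\PP$. We have $s_\gamma\le q\res\gamma$ because $q\res\gamma$ is the greatest lower bound of the $q\res\gamma'$ for $\gamma'<\gamma$. An index which is changed at stage $\gamma$ was already changed at an earlier stage.

(ii) Let $\gamma<\xi$ be the level of $x$. Applying Lemma \ref{step} to $q\res(\gamma+1)$ and $q\res\gamma$, we find $r\le q\res(\gamma+1)$ living below $\gamma+1$, with $x\in D^r_\alpha$ and with all changed indices in $Z_\alpha(\gamma)$. Now apply (i) with $\delta=\gamma+1$ and $Z=Z_\alpha$.
\end{proof}

\begin{theorem}\label{cc}
$\PP$ is $\lambda^+$-cc.
\end{theorem}

\begin{proof}
Let $(p_\delta)_{\delta<\lambda^+}$ be conditions, and let $\{w_i:i<\lambda^+\}$ contain all their indices. For $\delta$ of cofinality $\lambda$, call $(p_\delta\res\delta)[\{w_i:i<\delta\}]$ the \textit{trace} of $p_\delta$. The trace is small, so for some $\eta<\delta$ it lives below $\eta$ and has its indices in $\{w_i:i<\eta\}$. For each $\eta$ there are at most $\lambda^{<\lambda}=\lambda$ such diagrams. By Fodor's lemma, the trace is constant on a stationary set $S$. Let $W$ be its set of indices, and let $Z=\bigcup_{\alpha\in W}Z_\alpha$. By (S2) and (S3), $Z$ is a schedule whose clashes are bounded.

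Fix $\delta_0\in S$ and let $p=p_{\delta_0}$. Choose $\delta\in S$ above $\delta_0$ and above all clashes of $Z$, such that $p$ lives below $\delta$ and $u^p\subseteq\{w_i:i<\delta\}$. Let $q=p_\delta$.  Then
\[
u^p\cap u^q=W\qquad\text{and}\qquad(p\res\delta_0)[W]=(q\res\delta)[W].
\]

Let $r$ be $p$ together with the maps $f^q_\beta\res\delta$ for $\beta\in u^q\setminus W$. For these $\beta$ we have $B^q_\beta\res\delta\isub C^q\res\delta=C^p\res\delta_0\isub C^p$, so $r$ is a diagram. Clearly $r\le p$. Also $r\le q\res\delta$: the indices outside $W$ are unchanged, and for those in $W$ condition \eqref{promise} holds because $p\le p\res\delta_0$. By Lemma \ref{poset}(ii), $r\in\PP$.

Now $r$ lives below $\delta$ and $\Ch(r,q\res\delta)\subseteq W\subseteq Z(\delta)$. By Proposition \ref{lifting}(i), $r$ is compatible with $q$, and hence so is $p$.
\end{proof}

\section{Universal models}\label{sec:universal}

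It remains to build a system which takes care of every model. Recall that $\bb(\lambda^+)$ is the least size of a family of functions $\lambda^+\to\lambda^+$ which no single function dominates modulo bounded sets. It is regular, and $\lambda^{++}\le\bb(\lambda^+)\le2^{\lambda^+}$.

Given fewer than $\bb(\lambda^+)$ clubs of $\lambda^+$, some club is contained in each of them modulo a bounded set. To see this, dominate their ``next element'' functions and take the closure points of the dominating function.

\begin{lemma}\label{extend}
Suppose we are given a system of length $\alpha<\bb(\lambda^+)$ and a $\PP_\alpha$-name $\dot H$ for a layered model with universe $U$. Then the system can be extended to length $\alpha+1$ so that $\dot H_\alpha$ is forced to be isomorphic to $\dot H$.
\end{lemma}

\begin{proof}
Let $\dot F$ name a witness function for $\dot H$. For $\nu<\lambda^+$ and each of the $\lambda$ many $\nu$-questions about $(\dot H,\dot F)$, fix a maximal antichain of conditions deciding it. Let $\mathcal A_\nu$ be the union of these antichains. By Theorem \ref{cc}, $|\mathcal A_\nu|\le\lambda$.

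We first find a schedule $Z^-$ which eventually contains each index occurring in these conditions. If $\alpha=0$, let $Z^-$ be empty. Otherwise, let $\{\beta_i:i<\lambda^+\}\subseteq\alpha$ contain all those indices. For $\beta<\alpha$, let $b_\beta(i)<\lambda^+$ be greater than every clash of $Z_\beta\cup Z_{\beta_i}$. Choose $h\colon\lambda^+\to\lambda^+$ which dominates every $b_\beta$ modulo bounded sets, and such that $h(i)>i$ and $h(i)\ge b_{\beta_j}(i)$ for all $j\le i$. Put
\[
Z^-(\gamma)=\bigcup\{Z_{\beta_i}(\gamma):h(i)\le\gamma\}.
\]
This is a schedule, and it has the following properties.
\begin{enumerate}[(a)]
\item $Z^-$ has no clashes. A clash $\gamma$ would be a clash of $Z_{\beta_j}\cup Z_{\beta_i}$ for some $j\le i$ with $\gamma\ge h(i)\ge b_{\beta_j}(i)$.
\item The busy levels of $Z^-$ form a nonstationary set. Since $h(i)>i$, they lie in the diagonal union of the sets of busy levels of the $Z_{\beta_i}$.
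\item For $\beta<\alpha$, the clashes of $Z^-\cup Z_\beta$ are bounded. By (a) and (S2), any such clash $\gamma$ satisfies $h(i)\le\gamma<b_\beta(i)$ for some $i$, and $h(i)<b_\beta(i)$ holds for only boundedly many $i$.
\end{enumerate}

Choose a club $E\subseteq\lambda^+$ which contains no busy level of $Z^-$ and, for each $\beta<\alpha$, only boundedly many busy levels of $Z_\beta$. For $\nu<\lambda^+$, choose $\gamma_\nu\in E$ greater than $\sup_{\nu'<\nu}\gamma_{\nu'}$, and so large that every condition in $\mathcal A_\nu$ lives below $\gamma_\nu$ and has its indices in $Z^-(\gamma_\nu)$. Let
\[
A_\alpha=\{\gamma_\nu:\nu<\lambda^+\}\qquad\text{and}\qquad Z_\alpha(\gamma)=Z^-(\gamma)\cup\{\alpha\}.
\]
Let $(\dot H_\alpha,\dot F_\alpha)$ be the copy of $(\dot H,\dot F)$ obtained by renaming each level $\nu$ as $\gamma_\nu$.

Then (S1) is clear. So is (S4), because the $\gamma_\nu$-questions about the copy are the $\nu$-questions about the original. The set $A_\alpha$ contains none of its limit points, so it is nonstationary. Finally, a clash involving the new index $\alpha$ must lie in $E$ and be busy for the other schedule concerned. So (S2) and (S3) follow from (a)--(c) and the choice of $E$.
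\end{proof}

\begin{theorem}\label{main}
Let $\lambda=\lambda^{<\lambda}$ be uncountable and suppose that $\bb(\lambda^+)=2^{\lambda^+}=\theta$. Let $T$ be $\NSOP_3$ with $|T|<\lambda$. Then some ${<}\lambda$-closed, $\lambda^+$-cc poset forces that $2^\lambda=\theta$ and that $T$ has a universal model of size $\lambda^+$.
\end{theorem}

\begin{proof}
Every $\NSOP_3$ theory is $\NSOP_2$ \cite{Ch}, and every $\NSOP_2$ theory is $\NSOP_1$ \cite{Mu}. So the previous sections apply to $T$.

First add $\theta$ Cohen subsets of $\lambda$. This forcing is ${<}\lambda$-closed and $\lambda^+$-cc, and it preserves $\lambda^{<\lambda}=\lambda$ and $2^{\lambda^+}=\theta$. It also preserves $\bb(\lambda^+)=\theta$, since by the chain condition every name for a function $\lambda^+\to\lambda^+$ is bounded by a ground model function. Closure and the chain condition pass to two-step iterations, so we may assume that $2^\lambda=\theta$.

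Using Lemma \ref{extend} at successor steps and unions at limits, build a system of length $\theta$. The poset $\PP_\theta=\bigcup_{\alpha<\theta}\PP_\alpha$ has size $\theta$. It is ${<}\lambda$-closed by Lemma \ref{poset}(iii) and $\lambda^+$-cc by Theorem \ref{cc}. So it preserves cardinals and the value of $2^\lambda$.

A layered model with universe $U$ is coded by a subset of $\lambda^+$. Since $\theta>\lambda^+$ is regular, each nice $\PP_\theta$-name for such a subset is a $\PP_\alpha$-name for some $\alpha<\theta$, and there are $\theta^{\lambda^+}=\theta$ such names. By the usual bookkeeping, we can therefore arrange that in the final extension every layered model with universe $U$ is isomorphic to some $H_\alpha$.

Let $G\subseteq\PP_\theta$ be generic and let $C=\bigcup_{p\in G}C^p$. This is a directed union of elementary extensions, so it is a model of $T$ of size at most $\lambda^+$. Any index can be added to any condition, with the identity on $M_0$ as its map. So, by Proposition \ref{lifting}(ii), the map $f_\alpha=\bigcup\{f^p_\alpha:p\in G,\ \alpha\in u^p\}$ is defined on all of $H_\alpha$. It is an elementary embedding into $C$, by the conditions $(*)_{\alpha,\gamma}$ and because $p\in G$ implies $p^{\alpha,\gamma}\in G\cap\PP_\alpha$.

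Now let $N\models T$ have size $\lambda^+$ in the extension. After enlarging $N$, we may assume that $M_0\prec N$. Write $N$ as the union of a continuous elementary chain $(N_\nu)_{\nu<\lambda^+}$ with $N_0=M_0$ and $|N_{\nu+1}\setminus N_\nu|=\lambda$. This shows that $N$ is isomorphic to a layered model with universe $U$, and hence to some $H_\alpha$. So $N$ embeds elementarily into $C$.
\end{proof}

\begin{remark}
Under GCH, the hypotheses hold for every regular uncountable $\lambda$, with $\theta=\lambda^{++}$. For any larger regular $\theta$, they hold in a cardinal-preserving extension with no new $\lambda$-sequences, by a theorem of Cummings and Shelah \cite{CS}.
\end{remark}

\begin{corollary}\label{all}
If in addition $\lambda>2^{\aleph_0}$, then a single ${<}\lambda$-closed, $\lambda^+$-cc poset forces that $2^\lambda=\theta$ and that every countable $\NSOP_3$ theory has a universal model of size $\lambda^+$.
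\end{corollary}

\begin{proof}
Up to renaming symbols there are $2^{\aleph_0}$ such theories, and ${<}\lambda$-closed forcing adds no new ones. Let $T$ be their disjoint union. Every formula of $T$ is equivalent to a finite disjunction of conjunctions of formulas about separate summands. Along an indiscernible sequence, such a formula is consistent iff, for some disjunct, each conjunct is consistent. So $T$ inherits Kim's lemma for coheir sequences from its summands, and is $\NSOP_1$ by \cite[Theorem 3.16]{KR20}. Apply Theorem \ref{main} to $T$. Each summand of a universal model of $T$ is universal for its own theory.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We finish by showing that Theorem \ref{main} fails one step higher in the hierarchy. The example and the argument are a version of Shelah's olive property \cite{Sh16}. We include them so that the two results can be compared in the same model of set theory.

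Let $\mathcal K$ be the class of structures with binary relations $P,Q$ and a ternary relation $R$ in which no elements $x,h,y,z$ satisfy
\[
P(x,h)\wedge Q(h,y)\wedge Q(h,z)\wedge R(x,y,z).
\]
Any two of these variables occur together in a conjunct, so the finite members of $\mathcal K$ form a Fra\"iss\'e class with free amalgamation. The theory $T_{\mathcal K}$ of its limit is therefore $\NSOP_4$ \cite{Co}. Its models belong to $\mathcal K$, and every infinite member of $\mathcal K$ embeds in a model of $T_{\mathcal K}$ of the same size.

By a \textbf{club guessing sequence} we mean a sequence $(c_\delta)_{\delta\in S}$, with $S\subseteq\lambda^+$ and each $c_\delta\colon\lambda\to\delta$ strictly increasing, such that every club of $\lambda^+$ contains the range of some $c_\delta$.

\begin{proposition}[after Shelah]\label{olive}
If there is a club guessing sequence and $2^\lambda>\lambda^+$, then $T_{\mathcal K}$ has no universal model of size $\lambda^+$.
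\end{proposition}

\begin{proof}
Let $J_{\delta,i}=[c_\delta(i),c_\delta(i+1))$. For $X\subseteq\lambda$, define a structure $N_X$ on $\lambda^+$ as follows:
\begin{itemize}
\item $P(x,h)$ holds iff $x<h$.
\item $Q(h,\delta)$ holds iff $\delta\in S$ and $h\in J_{\delta,i}$ for some $i\in X$.
\item $R(x,y,\delta)$ holds iff $\delta\in S$ and $x,y\in J_{\delta,i}$ for some $i\notin X$.
\end{itemize}
A forbidden configuration would have $x<h<y$ with $x,y\in J_{z,i}$ and $i\notin X$. Then $h\in J_{z,i}$, which contradicts $Q(h,z)$. So $N_X\in\mathcal K$.

Let $N\in\mathcal K$ have universe $\lambda^+$, and let $f\colon N_X\to N$ be an embedding. Choose $\delta\in S$ such that every $c_\delta(i)$ is the universe of an elementary substructure of $(N,<,f)$, and let $b=f(\delta)$. Fix $i<\lambda$, and write $\gamma=c_\delta(i)$ and $\gamma'=c_\delta(i+1)$. We claim that $i\in X$ iff
\[
N\models(\forall x<\gamma')\bigl(P(x,b)\to(\exists h<\gamma')(P(x,h)\wedge Q(h,b))\bigr).
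\]

Suppose that $i\in X$, and let $x<\gamma'$ satisfy $P(x,b)$. By elementarity, there is $y\in[\gamma,\gamma')$ with $P(x,f(y))$. Then $h=f(y)$ is as required.

Suppose that $i\notin X$. Then $x=f(\gamma)$ is below $\gamma'$ and satisfies $P(x,b)$. If some $h<\gamma'$ satisfied $P(x,h)\wedge Q(h,b)$, then by elementarity there would be $y\in[\gamma,\gamma')$ with $Q(h,f(y))$. Since $R(x,f(y),b)$ holds, this would contradict $N\in\mathcal K$.

Thus $X$ is determined by the pair $(\delta,b)$. So at most $\lambda^+$ of the $2^\lambda$ structures $N_X$ embed into $N$.
\end{proof}

\begin{corollary}
Assume $V=L$, and let $\lambda$ be regular and uncountable. For $n\ge1$, the following are equivalent:
\begin{enumerate}[(i)]
\item For every countable $\NSOP_n$ theory $T$, some ${<}\lambda$-closed, $\lambda^+$-cc poset forces that $2^\lambda>\lambda^+$ and that $T$ has a universal model of size $\lambda^+$.
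\item $n\le3$.
\end{enumerate}
\end{corollary}

\begin{proof}
((ii) $\Rightarrow$ (i)) This is Theorem \ref{main} with $\theta=\lambda^{++}$.

((i) $\Rightarrow$ (ii)) In $L$, diamond holds on the ordinals below $\lambda^+$ of cofinality $\lambda$, so there is a club guessing sequence. It remains one after any $\lambda^+$-cc forcing, since every club of $\lambda^+$ in the extension contains a ground model club. By Proposition \ref{olive}, $T_{\mathcal K}$ is a counterexample to (i) for every $n\ge4$.
\end{proof}

\begin{thebibliography}{KrR18}

\bibitem[Bos25]{Bo} Y. Bossut, \emph{Looking for stabilizers in NSOP$_1$}, arXiv:2505.15573 (2025).

\bibitem[Che26]{Ch} A. Chernikov, \emph{SOP$_2$ = SOP$_3$}, arXiv:2608.13291 (2026).

\bibitem[Con17]{Co} G. Conant, \emph{An axiomatic approach to free amalgamation}, J. Symb. Log. \textbf{82} (2017).

\bibitem[CS95]{CS} J. Cummings and S. Shelah, \emph{Cardinal invariants above the continuum}, Ann. Pure Appl. Logic \textbf{75} (1995).

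\bibitem[D\v{z}a05]{Dz} M. D\v{z}amonja, \emph{Club guessing and the universal models}, Notre Dame J. Form. Log. \textbf{46} (2005); arXiv:math/0608330.

\bibitem[DS04]{DS04} M. D\v{z}amonja and S. Shelah, \emph{On the existence of universal models}, Arch. Math. Logic \textbf{43} (2004), 901--936.

\bibitem[DS06]{DS06} M. D\v{z}amonja and S. Shelah, \emph{On properties of theories which preclude the existence of universal models}, Ann. Pure Appl. Logic \textbf{139} (2006); arXiv:math/0009078.

\bibitem[KR20]{KR20} I. Kaplan and N. Ramsey, \emph{On Kim-independence}, J. Eur. Math. Soc. \textbf{22} (2020); arXiv:1702.03894.

\bibitem[KR21]{KR21} I. Kaplan and N. Ramsey, \emph{Transitivity of Kim-independence}, Adv. Math. \textbf{379} (2021); arXiv:1901.07026.

\bibitem[KS92]{KS} M. Kojman and S. Shelah, \emph{Nonexistence of universal orders in many cardinals}, J. Symb. Log. \textbf{57} (1992), 875--891.

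\bibitem[KrR18]{KrR} A. Kruckman and N. Ramsey, \emph{Generic expansion and Skolemization in NSOP$_1$ theories}, Ann. Pure Appl. Logic \textbf{169} (2018).

\bibitem[Mek90]{Me} A. Mekler, \emph{Universal structures in power $\aleph_1$}, J. Symb. Log. \textbf{55} (1990).

\bibitem[MG25]{MG} A. Miguel-G\'omez, \emph{Abstract independence relations in neostability theory}, arXiv:2511.07333 (2025).

\bibitem[Mut25]{Mu} S. Mutchnik, \emph{On NSOP$_2$ theories}, J. Eur. Math. Soc. (2025).

\bibitem[She90]{Sh90} S. Shelah, \emph{Universal graphs without instances of CH: revisited}, Israel J. Math. \textbf{70} (1990).

\bibitem[She93]{Sh93} S. Shelah, \emph{The universality spectrum: consistency for more classes}, in: Combinatorics, Paul Erd\H{o}s is Eighty, Vol. 1, J\'anos Bolyai Math. Soc., 1993.

\bibitem[She96]{Sh96} S. Shelah, \emph{Toward classifying unstable theories}, Ann. Pure Appl. Logic \textbf{80} (1996); arXiv:math/9508205.

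\bibitem[She16]{Sh16} S. Shelah, \emph{No universal group in a cardinal}, Forum Math. \textbf{28} (2016); arXiv:1311.4997.

\end{thebibliography}
\end{document}
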